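\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round,authoryear]{natbib}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\Oc}{\mathcal O}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sym}{Sym}

\title{A $(k+\varepsilon)$-competitive $k$-server algorithm in near-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The work function algorithm attains the optimal competitive ratio $k$ for the $k$-server problem, but its known implementations either enumerate exponentially many configurations or revisit the history at every request. Among efficient algorithms for general metrics, the best known ratio against an adaptive adversary is $2k^4$. We give a deterministic algorithm with ratio $k+\varepsilon$ on every metric space with integer distances at most $\Delta$. Its first $t$ moves can be computed in total time $t\cdot\poly\{k,1/\varepsilon,\log\Delta,\log(t/\gamma)\}$ by a randomised procedure that, with probability at least $1-\gamma$, never makes an error. A variant has amortised time $\poly(k,1/\varepsilon,\log\Delta)$ per request and is $(k+\varepsilon)$-competitive against adaptive offline adversaries. The bounds do not depend on the number of points, no preprocessing is needed, and the additive constant is $10k^2\Delta$. The algorithm uses a work function in which long moves are permitted only at rare checkpoints. This function is represented by a small polynomial matrix whose updates have low degree on average, and the moves are determined by its constant term.
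\end{abstract}

\section{Introduction}\label{sec:intro}

In the $k$-server problem of \citet{MMS}, $k$ servers occupy points of a metric space. Requests arrive one at a time, and a server must be brought to each request before the next is revealed. An algorithm is $c$-competitive if its total movement $\ALG$ is at most $c\,\OPT$ plus a constant, where $\OPT$ is the cost of the best solution in hindsight. On a space with more than $k$ points no deterministic algorithm has a ratio below $k$. Randomisation does not help against an adaptive offline adversary, who sees the servers before choosing each request and pays the optimal cost at the end \citep{BBKTW}. The matching upper bound is attained by the work function algorithm \citep{CL92}, for which \citet{KP} proved the ratio $2k-1$ and \citet{CKZ} recently proved the ratio $k$.

This optimal algorithm is expensive to run. On $n$ points it can be implemented with a table of about $\binom nk$ values. Alternatively, its moves can be obtained from a flow or matching problem on the past requests \citep{CKPV,RBM,RS}, and then the time for a request grows with the length of the history. Restarts bound that length without destroying competitiveness \citep{Colussi}. However, when the distances are integers up to $\Delta$, a distant server may need to wait for a number of requests of order $\Delta$ before it moves, and this is exponential in the number of bits of a distance. Fast $k$-competitive algorithms are known for special spaces such as trees \citep{CL91}.

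The lack of efficient competitive algorithms for general metrics was emphasised by \citet{CC}, who took time $\poly(n,\log\Delta)$ per request as the goal. They reached it with a randomised algorithm of ratio $O(\log n\log^2k)$. \citet{OAI} obtained the ratio $O(\log^2k)$, with time also polynomial in the logarithm of the number of requests and a possibly very large additive constant. Both results require an oblivious adversary, whose requests do not depend on the moves. For requests that may react to the moves, the best efficient algorithm that we know of is Harmonic, which \citet{Huang} showed to be $2k^4$-competitive against an adversary who must also serve the requests online. It has thus remained open whether a ratio close to $k$, or even of order $k$, is compatible with polynomial running time.

We show that it is, in the amortised sense. For every $\varepsilon\in(0,1]$ we define a deterministic algorithm with
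\begin{equation}\label{eq:ratio}
\ALG\le(k+\varepsilon)\,\OPT+10k^2\Delta ,
\end{equation}
and we compute its first $t$ moves online, simultaneously for all $t$ and with overall error probability at most $\gamma$, in time
\begin{equation}\label{eq:time}
t\cdot\poly\{k,1/\varepsilon,\log\Delta,\log(t/\gamma)\}.
\end{equation}
Random bits serve only to prevent cancellations in determinants, and the adversary may see each of them once it has been drawn. If \eqref{eq:ratio} is required only in expectation, the term $\log(t/\gamma)$ can be dropped.

We build on \citet{CKZ}, who represented the work function by the lowest exponents of the minors of a matrix and bounded the cost with a potential defined on its symmetric square. Computing directly with such a matrix requires power series to a precision of order $\Delta$ at every request. We avoid this in two stages. First, we restrict the offline solutions that enter the work function, so that their servers rest at few locations and make a move of length $D$ only at checkpoints whose spacing is proportional to $D$. The optimum changes little, and the potential argument survives. Second, we rescale the matrix by a system of prices, so that the next move can be found from constant terms alone. Because of the checkpoints, the total degree of all updates is near-linear in $t$, and the constant terms can be extracted by relaxed multiplication of power series \citep{vdH,GL}.

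\section{A sparse work function}\label{sec:wf}

Let $(M,d)$ be a metric space whose distances are integers bounded by a known integer $\Delta\ge2$. The algorithm only queries distances between initial positions and requests. A \emph{slot} is a labelled copy of a point of $M$, and distinct slots may have the same location. For a pseudometric $\rho$ and $k$-sets of slots $X,Y$, we write $\rho(X,Y)$ for the cost of a minimum perfect matching and $\rho(p,X)$ for the distance from a slot $p$ to the nearest element of $X$. Logarithms are to base two. Set
\[
q=\lceil100k^3/\varepsilon\rceil,\qquad B=q\Delta,\qquad L=1+\lfloor\log B\rfloor,\qquad m=(k^2+1)\{q(L+3)+2\}+k .
\]

The algorithm works in \emph{phases}. A phase ends as soon as the cost incurred in it reaches $B$, and only the positions of the servers are passed to the next phase. Requests at occupied points cause no movement and are ignored. The other requests $r_1,r_2,\ldots$ of a phase define its \emph{rounds}. After round $i$ the servers are at the locations of a $k$-set of slots $S_i$, and the cost of the round is $a_i=d(S_{i-1},S_i)$. We put $a_0=0$.

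Distances are rounded more finely as the phase proceeds. Let $\delta_1$ be the largest number of the form $2^h$, $h\in\mathbb Z$, not exceeding $\Delta/(kL)$, and let
\[
\delta_i=2^{-\lfloor\log i\rfloor}\delta_1,\qquad \rho_i(p,p')=\delta_i\lceil d(p,p')/\delta_i\rceil ,
\]
with $\delta_0=\delta_1$ and $\rho_0=\rho_1$. Each $\rho_i$ is a pseudometric, and
\begin{equation}\label{eq:round}
d\le\rho_i\le d+\delta_i,\qquad \rho_i\le\rho_{i-1}\le\rho_i+\delta_i,\qquad
\sum_{i=1}^{B}\delta_i\le\frac{\Delta}{k},\qquad \delta_i\ge\frac{\Delta}{2kLi}.
\end{equation}
The \emph{penalty} and the \emph{clock} of round $i$ are
\[
\pi_i=2\rho_i(r_i,S_{i-1})+(k+1)\delta_i,\qquad \tau_i=\tau_{i-1}+a_{i-1}+\pi_i,\qquad\tau_0=0 .
\]
The \emph{level} $\ell_i$ is the largest power of two that has a multiple in $(\tau_{i-1},\tau_i]$. This multiple is unique and is denoted by $x_i$. Since $\pi_i>2$, we have $\ell_i\ge2$.

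Slots are created in \emph{generations}. Generation $0$ has $k$ slots, with colours $1,\ldots,k$, at the starting position of each server, and $S_0$ contains, for each $c$, the slot of colour $c$ at the position of server $c$. Generation $i\ge1$ has $k$ coloured slots at the location of each element of $S_{i-1}$, and one uncoloured slot at the request, which we also call $r_i$. It \emph{expires} in the first round $j$ with $\tau_j\ge x_i+q\ell_i$. Generation $0$ never expires. Old locations are thus thinned out as in the exponential histograms of \citet{DGIM}.

\begin{definition}\label{def:alg}
The sparse work function algorithm maintains a set $P$ of slots and a function $f$ on the $k$-subsets of $P$. A phase starts with $P$ equal to generation $0$, with $f(S_0)=0$, and with $f=\infty$ elsewhere. Round $i$ consists of the following steps.
\begin{enumerate}
\item Add generation $i$ to $P$, with $f(Y)=\infty$ whenever $Y$ contains a new slot.
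\item Process, in a fixed order, all ordered pairs $(p,p')$ of distinct slots with $d(p,p')\le q\ell_i$. For each such pair, and every $Y$ with $p'\in Y$ and $p\notin Y$, set
\[
f(Y)\leftarrow\min\{f(Y),\,f(Y-p'+p)+\rho_i(p,p')\}.
\]
\item Add $\pi_i$ to $f(Y)$ for every $Y$ with $r_i\notin Y$.
\item Move to a set $S_i$ that minimises $f(Y)+\rho_i(Y,S_{i-1})$.
\item Remove from $P$ all slots of expired generations that are not in $S_i$.
\end{enumerate}
\end{definition}

Let $f_i$ be the function at the end of round $i$. It is the optimal cost in a restricted offline problem, where $k$ tokens move between slots along the pairs in step~2 and pay a penalty for each request they miss. Ties in step~4 may be broken arbitrarily until Section~\ref{sec:impl}, where we fix a deterministic rule. All proofs are in the appendix.

\begin{proposition}\label{prop:wf}
Consider the first $n$ rounds of a phase. Let $a=a_1+\cdots+a_n$, and let $\OPT_0$ be the optimal cost of serving $r_1,\ldots,r_n$ from $S_0$. Then:
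\begin{enumerate}
\item[i.] $r_i\in S_i$ for every $i$.
\item[ii.] $n\le B$, $a\le2B$, $\tau_n\le3a+4\Delta\le7B$, and $\sum_{i=1}^n\ell_i\le(L+3)\tau_n$.
\item[iii.] $|P|\le m$ at all times.
\item[iv.] $\min f_n\le(1+11/q)\,\OPT_0+10k\tau_n/q+\Delta$.
\end{enumerate}
\end{proposition}

By (i), the algorithm itself never misses a request. Part (iv) is the reason why the restrictions are affordable. A token that has to postpone a move of length $D$ waits for $O(D/q)$ units of the clock, and the penalties that it pays meanwhile are bounded by that waiting time.

\section{The competitive ratio}\label{sec:ratio}

\subsection{Representation by determinants}\label{sec:rep}

Let $\F$ be a field and let $\K$ be the field of formal Laurent series in $z^{\delta_B}$ over $\F$. Since $\delta_B<1$ is a power of two, all distances, rounded distances and penalties are multiples of $\delta_B$. For $g\in\K$, let $\nu(g)$ be the lowest exponent of $z$ in $g$, with $\nu(0)=\infty$. A matrix $Q\in\K^{k\times P}$ with columns $Q_p$ \emph{represents} $f$ if $\nu(\det Q_Y)=f(Y)$ for every $k$-set $Y$. This is the standard representation of a valuated matroid \citep{DW}.

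At the start of a phase, let $Q_{S_0}$ be the identity and let the other columns be zero. Step~1 adds zero columns, and step~5 removes columns. For a pair in step~2, choose a coefficient $\xi\in\F$ and set
\begin{equation}\label{eq:arc}
Q_{p'}\leftarrow Q_{p'}+\xi z^{\rho_i(p,p')}Q_p .
\end{equation}
In step~3, multiply the column $Q_{r_i}$ by $z^{-\pi_i}$ and then the first row by $z^{\pi_i}$.

\begin{proposition}\label{prop:rep}
If $Q$ represents $f$ before one of these operations, then it does so afterwards, provided that in \eqref{eq:arc} the coefficient $\xi$ avoids a set of at most $m^k$ values. This set is determined before $\xi$ is chosen.
\end{proposition}

A representation therefore exists over every infinite field. Over a large finite field it is obtained with high probability from random coefficients, as in the matching algorithm of \citet{Lovasz}.

\subsection{Comparison with the optimum}

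The function $f$ is not the work function of a $k$-server instance, so the theorem of \citet{CKZ} does not apply to it. We use their potential and adapt their argument to the operations above.

\begin{proposition}\label{prop:pot}
In the setting of Proposition~\ref{prop:wf}, $a\le k\min f_n+k^2\Delta$.
\end{proposition}

Combining this with Proposition~\ref{prop:wf}\,(iv) and summing over the phases gives the first main result.

\begin{theorem}\label{thm:ratio}
On every request sequence and for every rule for breaking ties, the sparse work function algorithm satisfies $\ALG\le(k+\varepsilon)\,\OPT+10k^2\Delta$.
\end{theorem}

\section{Implementation in near-linear time}\label{sec:impl}

\subsection{Prices and normal forms}

In round $i$ write $\zeta=z^{\delta_i}$. A \emph{price} is a function $y:P\to\delta_i\mathbb Z$ with $|y(p)-y(p')|\le\rho_i(p,p')$ for all $p,p'$. We put $y(Y)=\sum_{p\in Y}y(p)$.

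\begin{definition}
A normal form of $Q$ for the price $y$ is a matrix
\[
R=G\,Q\,\diag(z^{y(p)}),\qquad G\in\mathrm{GL}_k(\K),
\]
whose entries are polynomials in $\zeta$ and whose constant term $R(0)$ has rank $k$.
\end{definition}

If $Q$ represents $f$, then $\nu(\det R_Y)=\nu(\det G)+f(Y)+y(Y)$, and the minimum of this quantity over $Y$ is zero. Hence
\begin{equation}\label{eq:normal}
\min_Y\{f(Y)+y(Y)\}=-\nu(\det G),
\end{equation}
and the minimisers are exactly the column bases of $R(0)$. In particular, the column matroid of $R(0)$ depends on $f$ and $y$ but not on the coefficients $\xi$. The implementation keeps $R$ and $y$, and never forms $f$, $Q$ or $G$.

We regard $R$ as a vector in $\F[\zeta]^{km}$, padded with zero columns. An \emph{update} is a replacement $R\leftarrow\zeta^{-e}AR$, where $e\in\{0,1\}$, $A$ is a $km\times km$ matrix over $\F[\zeta]$, and the result is again polynomial. Its \emph{degree} is the degree of $A$ in $\zeta$.

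\begin{proposition}\label{prop:round}
There is a deterministic rule for step~4 with the following property. Suppose that the coefficients $\xi$ avoid the sets in Proposition~\ref{prop:rep}. Then round $i$ can be carried out, while maintaining a price and a normal form, by
\begin{enumerate}
\item[i.] the substitution $\zeta\mapsto\zeta^2$, if $\delta_i\ne\delta_{i-1}$;
\item[ii.] at most $m^2$ updates of degree at most $2q\ell_i/\delta_i+2$;
\item[iii.] at most $2\pi_i/\delta_i+2$ updates of degree at most $2$.
\end{enumerate}
Each update, and the set $S_i$, is determined in $\poly(m)$ arithmetic operations and distance queries, with access to $R$ only through its current constant term.
\end{proposition}

The rule is a dual ascent of the kind used for weighted and valuated matroid intersection \citep{Frank,Murota}. The price from the previous round is nearly optimal, so the number of iterations is controlled by the penalty and not by the diameter.

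\subsection{Computation}

Even a single update may touch as many coefficients as there have been rounds, so we cannot perform the updates one by one. However, a coefficient of degree $h$ cannot reach the constant term in fewer than $h$ updates. The high coefficients can therefore be updated in batches, by fast polynomial multiplication; see Proposition~\ref{prop:online} in the appendix. The total time is then near-linear in the number of updates plus the sum of their degrees. Over $n$ rounds both are at most $n\cdot\poly(m)$, by Propositions~\ref{prop:wf}\,(ii) and~\ref{prop:round}. This leads to the second main result, in which time means bit operations and distance queries.

\begin{theorem}\label{thm:time}
Suppose that each request may depend on all previous moves and on all random bits drawn so far.
\begin{enumerate}
\item[i.] For every $\gamma\in(0,1/2]$ there is a randomised online procedure for which, with probability at least $1-\gamma$, the following holds for all $t$. Its first $t$ moves are those of the deterministic algorithm in Definition~\ref{def:alg} with the rule in Proposition~\ref{prop:round}, and they are computed within the time \eqref{eq:time}.
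\item[ii.] There is a randomised online algorithm that always serves the first $t$ requests in time $t\cdot\poly(k,1/\varepsilon,\log\Delta)$, and that satisfies
\[
E(\ALG)\le(k+\varepsilon)\,E(\OPT)+10k^2\Delta
\]
against every adaptive offline adversary that makes a bounded number of requests.
\end{enumerate}
\end{theorem}

\section{Discussion}

Theorems~\ref{thm:ratio} and~\ref{thm:time} show that the optimal ratio can be approached arbitrarily closely in polynomial amortised time, with an additive constant of the same order as in the bound of \citet{CKZ}. They do not give a polynomial bound for each individual request, since an expensive request late in a phase may take time proportional to the number of rounds before it. The memory may be of the same order.

The fast implementation is also not free of randomness. Storing $f$ as a table and breaking ties lexicographically gives a deterministic implementation with worst-case time $m^{k+O(1)}$ per request, which is polynomial in $\log\Delta$ and $1/\varepsilon$ for each fixed $k$. We leave open whether a deterministic implementation, or a worst-case bound, can be polynomial in $k$ as well.

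\appendix
\setcounter{equation}{0}
\renewcommand{\theequation}{A\arabic{equation}}
\section{Proofs}

\subsection{Preliminaries}

We use three standard algorithmic facts. Two polynomials of degree $D$ over any field can be multiplied in $D\cdot\poly(\log D)$ field operations \citep{CK}. The polynomial $X^{2\cdot3^j}+X^{3^j}+1$ is irreducible over $\F_2$ for all $j\ge0$ \citep[Chapter~1]{vanLint}, which gives explicit fields of order $2^{2\cdot3^j}$. Finally, consider a matroid on $P$, given by an independence oracle, and sets $P_s\subseteq P$ for $s\in S$. Either these sets have distinct representatives that form an independent set, or $\bigcup_{s\in T}P_s$ has rank less than $|T|$ for some $T\subseteq S$ \citep{Rado}. The deterministic matroid intersection algorithm finds the representatives or such a set $T$ in polynomial time \citep[Chapter~41]{Schrijver}.

The next proposition is a version of relaxed multiplication \citep{vdH,GL}.

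\begin{proposition}\label{prop:online}
Let $v_0,v_1,\ldots\in\F[\zeta]^N$ satisfy $v_j=\zeta^{-e_j}A_jv_{j-1}$, where $e_j\in\{0,1\}$ and $A_j\in\F[\zeta]^{N\times N}$. Suppose that $v_0$ is given and that $(e_j,A_j)$ is revealed only after $v_{j-1}(0)$ has been output. There is an algorithm that, for every $J$, outputs $v_1(0),\ldots,v_J(0)$ within $W\cdot\poly(N,\log W)$ field operations, where $W=J+\deg v_0+\sum_{j\le J}\deg A_j$. The whole vector $v_J$ can be produced within the same bound.
\end{proposition}

\begin{proof}
A block is an interval of indices $(j-h,j]$, where $h$ is a power of two dividing $j$. When a block is complete, compute its product $A_j\cdots A_{j-h+1}$ from the products of its two halves. The blocks of a given length are disjoint, so their number plus the sum of the degrees of their products is at most $W$. There are at most $1+\log J$ lengths, so all these products are obtained within the stated bound.

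For $j\ge1$, let $h$ be the largest power of two dividing $j$. We compute and store $v_j$ modulo $\zeta^{2h}$ from the identity
\[
v_j=\zeta^{-e}A_j\cdots A_{j-h+1}v_{j-h},\qquad e=e_{j-h+1}+\cdots+e_j\le h .
\]
This needs the block product and $v_{j-h}$ only modulo $\zeta^{3h}$. The latter is available, because either $j-h=0$, or $2h$ divides $j-h$ and $v_{j-h}$ was stored at least modulo $\zeta^{4h}$. The cost is $h\cdot\poly(N,\log W)$, and each $h$ occurs for at most $J/h$ indices. To produce all of $v_J$, split $(0,J]$ into at most $1+\log J$ blocks and apply their products to $v_0$ in turn.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:wf}}

\noindent(i) We prove by induction that also $f_i(S_i)<\infty$ and $f_i(Y)+\rho_i(Y,S_i)\ge f_i(S_i)$ for all $Y$. Both are clear for $i=0$. In round $i$, write $S=S_{i-1}$, $r=r_i$ and $F=f_{i-1}(S)$. By \eqref{eq:round},
\[
f(Y)+\rho_i(Y,S)\ge F-k\delta_i
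\]
at the start of the round. Step~2 preserves this inequality, since $\rho_i(p,p')+\rho_i(Y,S)\ge\rho_i(Y-p'+p,S)$. Thus every set that misses $r$ has objective value at least $F+2\rho_i(r,S)+\delta_i$ in step~4.

Let $s\in S$ be nearest to $r$. The interval $(\tau_{i-1},\tau_i]$ contains no multiple of $2\ell_i$, so $d(s,r)\le\pi_i/2<\ell_i$ and the pair $(s,r)$ is processed in step~2. As that step only decreases $f$, after it we have
\begin{equation}\label{eq:near}
f(S-s+r)+\rho_i(s,r)\le F+2\rho_i(r,S).
\end{equation}
Step~3 does not change the left side. Hence $r\in S_i$ and $f_i(S_i)<\infty$. Finally, the triangle inequality and the choice of $S_i$ give $f(Y)+\rho_i(Y,S_i)\ge f(Y)+\rho_i(Y,S)-\rho_i(S_i,S)\ge f(S_i)$.

\medskip\noindent(ii) By (i), $1\le d(r_i,S_{i-1})\le a_i\le k\Delta$. The cost before the last round is less than $B$, so $n\le B$ and $a\le B+k\Delta\le2B$. Also $\pi_i\le2a_i+(k+3)\delta_i$, and \eqref{eq:round} gives $\tau_n\le3a+4\Delta\le7B$. The levels lie between $2$ and $7B$, so they take at most $L+3$ values. The rounds of level $\ell$ have distinct multiples $x_i\le\tau_n$ of $\ell$, so their levels sum to at most $\tau_n$.

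\medskip\noindent(iii) Call a generation \emph{alive} if it has been created and has not expired. If generation $i$ has level $\ell$ and is alive after round $j$, then $\tau_j-q\ell<x_i\le\tau_j$. There are thus at most $q$ such generations of each level. During the next round, $P$ consists of these generations, generation $0$, the new generation and at most $k$ further slots of $S_j$.

\medskip\noindent(iv) We construct a solution of the restricted problem in three stages.

\emph{Parents.} Put $\ell_0=\infty$. The parent of generation $i\ge1$ is the largest $j<i$ with $\ell_j>\ell_i$. Since $x_i$ is an odd multiple of $\ell_i$, both $x_i-\ell_i$ and $x_i+\ell_i$ are multiples of $2\ell_i$. The first is either zero or belongs to the clock interval of an earlier round of higher level, and the second exceeds $\tau_i$. Therefore
\begin{equation}\label{eq:parent}
x_i-\ell_i\le\tau_j<\tau_i<x_i+\ell_i .
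\end{equation}
This has two consequences. First, each slot of generation $i$ is within distance
\[
\pi_i+a_{i-1}+\cdots+a_j\le\tau_i-\tau_j<2\ell_i
\]
of a location at which generation $j$ has slots of all colours. Second, the parent does not expire before generation $i$. Indeed, if $j\ge1$, then $x_j>\tau_j-\ell_j\ge x_i-\ell_i-\ell_j$, so that
\[
x_j+q\ell_j>x_i-\ell_i+2(q-1)\ell_i\ge x_i+q\ell_i .
\]
Note also that generation $i$ expires after round $i$, in a round whose clock interval contains $x_i+q\ell_i$. That round has level at least $\ell_i$.

\emph{Retreats.} Fix a colour $c$, and let $p$ belong to a generation that is alive after round $i-1$. If it is still alive after round $i$, set $\varphi_i(p)=p$. Otherwise, follow parents to the first generation that is alive after round $i$, and let $\varphi_i(p)$ be a slot of colour $c$ in it that is nearest to $p$. All generations left on the way expire in round $i$.

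Suppose that $\varphi_{s+1},\ldots,\varphi_t$ are applied in succession to a slot, and that at least one generation is left. The generations left form a chain of parents, so their levels are increasing powers of two. If $j$ is the last of them, then the total distance $H$ travelled satisfies
\begin{equation}\label{eq:retreat1}
H\le4\ell_j\le4\max_{s<i\le t}\ell_i .
\end{equation}
If the starting slot is $r_s$, then summing \eqref{eq:parent} along the chain gives $\tau_s-\tau_j\le2\ell_j$. Since $\tau_j<x_j+\ell_j$ and $\tau_t\ge x_j+q\ell_j$, we obtain $\tau_t-\tau_s\ge(q-3)\ell_j$. In that case,
\begin{equation}\label{eq:retreat2}
H\le4(\tau_t-\tau_s)/(q-3).
\end{equation}

\emph{Tokens.} Fix an optimal solution for $r_1,\ldots,r_n$, assign each request to one server that covers it, and let $o_c$ be the distance travelled by server $c$. Let $u_0=v_0$ be the slot of colour $c$ in $S_0$. Define a guide by $u_i=r_i$ if $r_i$ is assigned to $c$, and $u_i=\varphi_i(u_{i-1})$ otherwise. The guide does not move before its first request. By \eqref{eq:retreat2} and the triangle inequality, its total length satisfies
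\begin{equation}\label{eq:guide}
U_c=\sum_{i=1}^nd(u_{i-1},u_i)\le o_c+8\tau_n/(q-3).
\end{equation}
Token $c$ follows its guide whenever it is allowed to. Call round $i$ \emph{good} for $c$ if $d(v_{i-1},u_i)\le q\ell_i$. Set $v_i=u_i$ in a good round and $v_i=\varphi_i(v_{i-1})$ in a bad round.

Each $v_i$ belongs to a generation that is alive after round $i$, and $d(v_{i-1},v_i)\le q\ell_i$ by \eqref{eq:retreat1}. Token $c$ uses only slots of colour $c$ and request slots assigned to $c$, so different tokens use disjoint sets of slots. Their moves in a round can therefore be made in the order in which step~2 processes the pairs. It follows that $\min f_n$ is at most the total rounded length of these moves plus the penalties for missed requests. Rounding adds at most $k\sum_i\delta_i\le\Delta$. A request assigned to $c$ is missed only in a round that is bad for $c$.

Consider a maximal run $s+1,\ldots,t$ of bad rounds for $c$, so that $v_s=u_s$. Let $\ell$ be the largest level in the run, and let $U$ and $H$ be the lengths of the guide and the token during it. Then $H\le4\ell$ by \eqref{eq:retreat1}. In a round $i$ of the run with level $\ell$,
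\[
q\ell<d(v_{i-1},u_i)\le H+U ,
\]
so $\ell\le U/(q-4)$. The interval $(\tau_s,\tau_t]$ contains no multiple of $2\ell$, so the penalties in the run sum to at most $2\ell$. In round $t+1$, if there is one, the token moves at most $H+U+d(u_t,u_{t+1})$. Over the run and that round, its movement and penalties thus exceed the length of the guide by at most $2H+2\ell\le10U/(q-4)$. In all other rounds the token moves with its guide. By \eqref{eq:guide},
\[
\min f_n\le\Bigl(1+\frac{10}{q-4}\Bigr)\Bigl(\OPT_0+\frac{8k\tau_n}{q-3}\Bigr)+\Delta ,
\]
which implies (iv) because $q\ge100$.\hfill$\square$

\subsection{Proof of Proposition~\ref{prop:rep}}

Steps~1 and~5 are immediate. Step~3 multiplies $\det Q_Y$ by $z^{\pi_i}$ if $r_i\notin Y$, and leaves it unchanged otherwise. The operation \eqref{eq:arc} affects only minors with $p'\in Y$ and $p\notin Y$, which become
\[
\det Q_Y\pm\xi z^{\rho_i(p,p')}\det Q_{Y-p'+p}.
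\]
Let $w$ be the new value of $f(Y)$. No exponent below $w$ occurs in this expression. If $w$ is finite, the coefficient of $z^w$ is a non-zero polynomial in $\xi$ of degree at most one. Each of the at most $m^k$ sets $Y$ therefore excludes at most one value.\hfill$\square$

\subsection{Proof of Proposition~\ref{prop:pot}}

Take $\F=\mathbb Q$ and choose the coefficients so that $Q$ represents $f$ throughout. Let $\Oc=\{g\in\K:\nu(g)\ge0\}$. A \emph{lattice} in a finite-dimensional vector space over $\K$ is the $\Oc$-module generated by a finite spanning family. Given coordinates, let $\mu(\Lambda)$ be the smallest value of $\nu$ on the maximal minors of a generating family of $\Lambda$. This does not depend on the family, by multilinearity. For lattices $\Lambda\subseteq\Lambda'$, the Smith normal form gives
\[
[\Lambda':\Lambda]:=\mu(\Lambda)-\mu(\Lambda')=\delta_B\dim_\F(\Lambda'/\Lambda)\ge0 .
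\]

Regard vectors in $\K^k$ as linear forms in $k$ variables, so that their products lie in the space $\Sym^2\K^k$ of quadratic forms, with the monomials as a basis. The potential of \citet{CKZ} is $\Psi=\mu(\Lambda)$, where
\[
\Lambda=\sum_{p,p'\in P}\Oc\,z^{-d(p,p')}Q_pQ_{p'}
\]
and the terms with $p=p'$ are included. Initially $\Psi$ is minus the sum of the pairwise distances in $S_0$, so $\Psi\ge-k(k-1)\Delta/2$. We use the classical identity $\det(\Sym^2A)=(\det A)^{k+1}$ for $k\times k$ matrices. Applied to the generators with $p,p'\in Y$, it gives
\begin{equation}\label{eq:upper}
\Psi\le(k+1)f(Y)\qquad\text{for every }Y .
\end{equation}

Step~1 does not change $\Lambda$, and step~5 can only shrink it. The operation \eqref{eq:arc} adds to the generator for $(p',u)$, $u\ne p'$, the element
\[
\xi z^{\rho_i(p,p')+d(p,u)-d(p',u)}\cdot z^{-d(p,u)}Q_pQ_u ,
\]
which is in $\Lambda$ by the triangle inequality. The new $Q_{p'}^2$ is an $\Oc$-combination of the old $Q_{p'}^2$, $Q_pQ_{p'}$ and $Q_p^2$, so it is in $\Lambda$ too. Hence none of these steps decreases $\Psi$.

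Now consider step~3 of round $i$. Write $S=S_{i-1}$, $r=r_i$ and $\pi=\pi_i$, let $g$ be the function $f$ just before this step, and put
\[
b_i=\min_{s\in S}\{g(S-s+r)+d(s,r)\}-f_{i-1}(S),\qquad b=\max(b_i,0).
\]
By \eqref{eq:near}, $b\le\pi$ and the column $w=Q_r$ is non-zero. The lattice $\Gamma=\sum_p\Oc\,z^{-d(r,p)}Q_p$ in $\K^k$ satisfies $w\in\Gamma$ and $w\Gamma\subseteq\Lambda$. Since $g(S)\le f_{i-1}(S)<\infty$, Cramer's rule gives $w=\sum_{s\in S}c_sQ_s$ with
\[
\nu(c_s)=g(S-s+r)-g(S)\ge b_i-d(s,r).
\]
Thus $z^{-b_i}w\in\Gamma$, and so $z^{-b}w\in\Gamma$.

After column $r$ has been multiplied by $z^{-\pi}$, all generators lie in $\Lambda+\Lambda_1$, where
\[
\Lambda_1=z^{-\pi}w\,(\Gamma+\Oc z^{-\pi}w).
\]
The module $(\Lambda+\Lambda_1)/\Lambda$ is a quotient of $\Lambda_1/w\Gamma$. As multiplication by $w$ is injective on $\K^k$,
\[
[\Lambda+\Lambda_1:\Lambda]\le k\pi+[\Gamma+\Oc z^{-\pi}w:\Gamma]\le k\pi+(\pi-b).
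\]
Scaling the column therefore decreases $\Psi$ by at most $(k+1)\pi-b$. Scaling the first row increases it by exactly $(k+1)\pi$. Altogether, round $i$ increases $\Psi$ by at least $b_i$.

The choice in step~4 gives $a_i+f_i(S_i)\le f_{i-1}(S_{i-1})+b_i+\delta_i$. Summing over $i$ and using \eqref{eq:upper} and \eqref{eq:round},
\[
a+f_n(S_n)\le(k+1)\min f_n+k(k-1)\Delta/2+\Delta/k .
\]
The result follows since $f_n(S_n)\ge\min f_n$.\hfill$\square$

\subsection{Proof of Theorem~\ref{thm:ratio}}

Fix an optimal solution for the whole sequence. If it pays $o$ during a phase, then $\OPT_0\le o+k\Delta$. Propositions~\ref{prop:wf} and~\ref{prop:pot} show that the cost $a$ of that phase satisfies
\begin{align}
a&\le k(1+11/q)(o+k\Delta)+10k^2(3a+4\Delta)/q+k\Delta+k^2\Delta\notag\\
&\le k(1+11/q)\,o+30k^2a/q+4k^2\Delta .\label{eq:phase}
\end{align}
There are at most $1+\ALG/(q\Delta)$ phases. Summing, and leaving some slack for later use, we get
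\begin{equation}\label{eq:sum}
\ALG\le k(1+11/q)\,\OPT+36k^2\ALG/q+6k^2\Delta .
\end{equation}
Here $11k/q\le0.11\varepsilon$ and $36k^2/q\le0.36\varepsilon/k$, so $(1-36k^2/q)^{-1}\le1+0.6\varepsilon/k$. Since $(k+0.11\varepsilon)(1+0.6\varepsilon/k)\le k+\varepsilon$ and $6\times1.6\le10$, the theorem follows.\hfill$\square$

\subsection{Proof of Proposition~\ref{prop:round}}

We maintain the invariant that $S_i$ is a basis of $R(0)$ at the end of round $i$. Initially $y=0$ and $R=Q$. In round $i$ write $S=S_{i-1}$, $r=r_i$, $\delta=\delta_i$, $\rho=\rho_i$ and $F=f_{i-1}(S)$, and define
\[
D(y)=\min_Y\{f(Y)+y(Y)\}-y(S).
\]
By the invariant, $D(y)=F$ at the start of the round. For every price and every $Y$,
\begin{equation}\label{eq:dual}
f(Y)+\rho(Y,S)\ge f(Y)+y(Y)-y(S)\ge D(y).
\end{equation}

The basic operation, which we call \emph{lowering} a set $Z\subseteq P$, is similar to the elementary step in order basis algorithms \citep{BL}. Let $h$ be the rank of $Z$ in $R(0)$. Multiply $R$ on the left by a constant invertible matrix so that the last $k-h$ rows of $R(0)$ vanish on $Z$. Then multiply the first $h$ rows by $\zeta$ and the columns in $Z$ by $\zeta^{-1}$. The result is polynomial. With the columns in $Z$ listed first, the constant term changes from
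\[
\begin{pmatrix}C_1&*\\0&C_2\end{pmatrix}\qquad\text{to}\qquad\begin{pmatrix}C_1&0\\ *&C_2\end{pmatrix},
\]
where $C_1$ has rank $h$ and $C_2$ has rank $k-h$. Its rank is therefore still $k$. Lowering is an update of degree at most $2$. If $y-\delta1_Z$ is a price, the result is a normal form for it, and \eqref{eq:normal} gives
\begin{equation}\label{eq:gain}
D(y-\delta1_Z)=D(y)+\delta(|S\cap Z|-h).
\end{equation}

If $\delta_i\ne\delta_{i-1}$, we first express $R$ in the new variable by the substitution $\zeta\mapsto\zeta^2$. The function
\begin{equation}\label{eq:extend}
y'(p)=\min_{p'\in P}\{y(p')+\rho(p,p')\}
\end{equation}
is a price for the new rounding, and $y-y'$ takes values in $\{0,\delta\}$ by \eqref{eq:round}. We lower the set on which $y'\ne y$ and replace $y$ by $y'$. In either case we now have $D(y)\ge F-k\delta$.

In step~1, we extend $y$ to the new slots by \eqref{eq:extend}, with the minimum over the old slots. In step~2, the operation \eqref{eq:arc} becomes
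\[
R_{p'}\leftarrow R_{p'}+\xi z^{\rho(p,p')+y(p')-y(p)}R_p .
\]
The exponent is a multiple of $\delta$ between $0$ and $2\rho(p,p')\le2(q\ell_i+\delta)$, which gives the updates in (ii). They change neither $G$ nor the rank of $R(0)$, so they preserve $D(y)$. In step~3, we lower $\{r\}$ exactly $\pi_i/\delta$ times while keeping $y$ fixed. This gives a normal form of the new $Q$, since the scaling of its first row can be absorbed in $G$. As $f$ does not decrease in this step, neither does $D(y)$.

For step~4, let $P_s=\{p:y(p)-y(s)=\rho(s,p)\}$ for $s\in S$. Apply a fixed matroid intersection algorithm to these sets and the column matroid of $R(0)$. If it returns a basis $Y$ of representatives, then both inequalities in \eqref{eq:dual} are equalities, so $Y$ is a minimiser and we set $S_i=Y$.

Otherwise it returns $T\subseteq S$ such that $Z=\bigcup_{s\in T}P_s$ has rank less than $|T|$. If $p\in P_s$ and $y(p')-y(p)=\rho(p,p')$, then $p'\in P_s$ by the triangle inequality. Hence $y(p')-y(p)\le\rho(p,p')-\delta$ for all $p\in Z$ and $p'\notin Z$, which shows that $y-\delta1_Z$ is a price. We lower $Z$, replace $y$ by this price and repeat. Since $T\subseteq Z$, each iteration increases $D(y)$ by at least $\delta$, by \eqref{eq:gain}. The value starts at no less than $F-k\delta$, and by \eqref{eq:near} and \eqref{eq:dual} it never exceeds $F+2\rho(r,S)$. There are thus at most $\pi_i/\delta$ iterations.

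Step~5 sets some columns outside the basis $S_i$ to zero. This is one update of degree zero, and it preserves the invariant. All choices of prices and of $S_i$ were made from distances and from the column matroid of $R(0)$, whose bases are the minimisers of $f(Y)+y(Y)$. The rule is therefore deterministic and does not depend on $\F$ or on the coefficients.\hfill$\square$

\subsection{Proof of Theorem~\ref{thm:time}}

Consider one phase and a number $\gamma'\in(0,1/2]$. Let $\F$ have order $2^\beta$, where $\beta$ is the least number of the form $2\cdot3^j$ with $2^\beta\ge Bm^{k+2}/\gamma'$. Draw each coefficient $\xi$ uniformly from $\F$ at the moment when it is used. Say that the phase \emph{fails} if some coefficient falls in the set excluded by Proposition~\ref{prop:rep}. At most $Bm^2$ coefficients are drawn, and until the first failure each has conditional probability at most $m^k2^{-\beta}$ of causing one. Whatever the past and the strategy of the adversary, the phase fails with probability at most $\gamma'$.

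Suppose that there is no failure in the first $n$ rounds. We perform them as in Proposition~\ref{prop:round}, and obtain the constant terms from Proposition~\ref{prop:online} with $N=km$. Whenever $\delta_i$ is halved, we compute all of $R$, substitute $\zeta^2$ for $\zeta$, and start that algorithm again from the result. This happens at most $L$ times.

By \eqref{eq:round} and Proposition~\ref{prop:wf}\,(ii), the number of updates is at most
\[
(m^2+2)n+2\tau_n/\delta_n\le(m^2+2+28qkL)\,n .
\]
Measured as exponents of $z$, their degrees sum to at most
\[
\Omega=\sum_{i=1}^n\{2m^2(q\ell_i+\delta_i)+4\pi_i+4\delta_i\}
\le2m^2\{7q(L+3)B+\Delta\}+28B+4\Delta .
\]
The same quantity bounds the degree of $R$. As $B=q\Delta$ and $k,q,L\le m$, we have $\Omega\le\Delta\cdot\poly(m)$, and \eqref{eq:round} gives $\Omega/\delta_n\le n\cdot\poly(m)$. Thus $W\le n\cdot\poly(m)$ in each use of Proposition~\ref{prop:online}.

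A field operation costs $\poly(\beta)$ bit operations. The prices and clock values are multiples of $\delta_B$ with $O(\log B)$ bits. An ignored request needs $k$ distance queries. Since $\log n\le L$, the first $t'$ requests of the phase take total time
\begin{equation}\label{eq:phasetime}
t'\cdot\poly\{m,\log(1/\gamma')\},\qquad m=\poly(k,1/\varepsilon,\log\Delta).
\end{equation}

\medskip\noindent(i) Use $\gamma'=\gamma/(2j^2)$ in the $j$th phase. With probability at least $1-\gamma$, no phase fails. On this event all moves are those of the deterministic algorithm. The first $t$ requests meet at most $t$ phases, so summing \eqref{eq:phasetime} gives \eqref{eq:time}.

\medskip\noindent(ii) Use $\gamma'=1/q$ in every phase. If the computation is about to exceed the bound \eqref{eq:phasetime}, or does not return a configuration covering the request, serve the rest of the phase by moving a nearest server. The time bound then always holds, and this safeguard is used only in failed phases. A failed phase costs at most $B+k\Delta\le2B$, and every other phase satisfies \eqref{eq:phase}, with the optimal solution chosen in hindsight.

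Let $J\le1+\ALG/B$ be the number of phases. The expected number of failed phases is at most $E(J)/q$, so their expected cost is at most $2\Delta E(J)$. Hence
\[
E(\ALG)\le k(1+11/q)\,E(\OPT)+30k^2E(\ALG)/q+6k^2\Delta\,E(J).
\]
This gives \eqref{eq:sum} for the expectations, and the proof is completed as for Theorem~\ref{thm:ratio}.\hfill$\square$

\begin{thebibliography}{99}

\bibitem[Beckermann and Labahn(1994)]{BL}
B.~Beckermann and G.~Labahn. A uniform approach for the fast computation of matrix-type Pad\'e approximants. \emph{SIAM J. Matrix Anal. Appl.}, 15:804--823, 1994.

\bibitem[Ben-David et~al.(1994)]{BBKTW}
S.~Ben-David, A.~Borodin, R.~Karp, G.~Tardos, and A.~Wigderson. On the power of randomization in on-line algorithms. \emph{Algorithmica}, 11:2--14, 1994.

\bibitem[Cantor and Kaltofen(1991)]{CK}
D.~G. Cantor and E.~Kaltofen. On fast multiplication of polynomials over arbitrary algebras. \emph{Acta Inform.}, 28:693--701, 1991.

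\bibitem[Chrobak et~al.(1991)]{CKPV}
M.~Chrobak, H.~Karloff, T.~Payne, and S.~Vishwanathan. New results on server problems. \emph{SIAM J. Discrete Math.}, 4:172--181, 1991.

\bibitem[Chrobak and Larmore(1991)]{CL91}
M.~Chrobak and L.~L. Larmore. An optimal on-line algorithm for $k$ servers on trees. \emph{SIAM J. Comput.}, 20:144--148, 1991.

\bibitem[Chrobak and Larmore(1992)]{CL92}
M.~Chrobak and L.~L. Larmore. The server problem and on-line games. In \emph{On-line Algorithms}, DIMACS Series 7, pages 11--64, 1992.

\bibitem[Coester and Cosson(2026)]{CC}
C.~Coester and R.~Cosson. Randomized $k$-server in polynomial time. arXiv:2605.01497, 2026.

\bibitem[Coester et~al.(2026)]{CKZ}
C.~Coester, E.~Koutsoupias, and M.~Zbysi\'nski. The $k$-server conjecture is true. arXiv:2609.15979, 2026.

\bibitem[Colussi(2012)]{Colussi}
L.~Colussi. Work function algorithm can forget history without losing competitiveness. arXiv:1203.4920, 2012.

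\bibitem[Datar et~al.(2002)]{DGIM}
M.~Datar, A.~Gionis, P.~Indyk, and R.~Motwani. Maintaining stream statistics over sliding windows. \emph{SIAM J. Comput.}, 31:1794--1813, 2002.

\bibitem[Dress and Wenzel(1992)]{DW}
A.~W.~M. Dress and W.~Wenzel. Valuated matroids. \emph{Adv. Math.}, 93:214--250, 1992.

\bibitem[Frank(1981)]{Frank}
A.~Frank. A weighted matroid intersection algorithm. \emph{J. Algorithms}, 2:328--336, 1981.

\bibitem[Giorgi and Lebreton(2014)]{GL}
P.~Giorgi and R.~Lebreton. Online order basis algorithm and its impact on the block Wiedemann algorithm. In \emph{Proc. ISSAC}, pages 202--209, 2014.

\bibitem[Huang(2026)]{Huang}
Y.~Huang. The Harmonic online $k$-server algorithm is $\poly(k)$-competitive. arXiv:2611.05669, 2026.

\bibitem[Koutsoupias and Papadimitriou(1995)]{KP}
E.~Koutsoupias and C.~H. Papadimitriou. On the $k$-server conjecture. \emph{J. ACM}, 42:971--983, 1995.

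\bibitem[Lov\'asz(1979)]{Lovasz}
L.~Lov\'asz. On determinants, matchings, and random algorithms. In \emph{Fundamentals of Computation Theory}, pages 565--574, 1979.

\bibitem[Manasse et~al.(1990)]{MMS}
M.~S. Manasse, L.~A. McGeoch, and D.~D. Sleator. Competitive algorithms for server problems. \emph{J. Algorithms}, 11:208--230, 1990.

\bibitem[Murota(1996)]{Murota}
K.~Murota. Valuated matroid intersection II: algorithms. \emph{SIAM J. Discrete Math.}, 9:562--576, 1996.

\bibitem[OpenAI(2026)]{OAI}
OpenAI. Uniform computation of the squared-logarithmic $k$-server bound. Preprint, \url{https://github.com/openai/math}, 2026.

\bibitem[Rado(1942)]{Rado}
R.~Rado. A theorem on independence relations. \emph{Quart. J. Math.}, 13:83--89, 1942.

\bibitem[Raghvendra and Sowle(2022)]{RS}
S.~Raghvendra and R.~Sowle. A scalable work function algorithm for the $k$-server problem. In \emph{Proc. SWAT}, 2022.

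\bibitem[Rudec et~al.(2013)]{RBM}
T.~Rudec, A.~Baumgartner, and R.~Manger. A fast work function algorithm for solving the $k$-server problem. \emph{Cent. Eur. J. Oper. Res.}, 21:187--205, 2013.

\bibitem[Schrijver(2003)]{Schrijver}
A.~Schrijver. \emph{Combinatorial Optimization: Polyhedra and Efficiency}. Springer, 2003.

\bibitem[van der Hoeven(2002)]{vdH}
J.~van der Hoeven. Relax, but don't be too lazy. \emph{J. Symbolic Comput.}, 34:479--542, 2002.

\bibitem[van Lint(1999)]{vanLint}
J.~H. van Lint. \emph{Introduction to Coding Theory}. Springer, third edition, 1999.

\end{thebibliography}

\end{document}
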